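\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\norm}{\operatorname{N}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Refined heights of CM cycles]{Refined heights of CM cycles and derivatives of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

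\begin{abstract}
The formula conjectured by Bruinier and Yang computes the arithmetic
degree of a Heegner divisor along a CM cycle on an orthogonal Shimura
variety. We refine it to an identity in a ray class group. For CM cycles
whose conductor $M$ is a product of split primes, the Artin symbol of the
restricted divisor in the ray class field modulo $M$ is the derivative of
a group ring element made of central values of Rankin $L$-functions. The
identity is exact, holds in every dimension, and allows improper
intersections. We deduce a $p$-adic height formula in every dimension
$n\geq 2$.
\end{abstract}

\maketitle

\section{Introduction}

The Gross-Zagier formula \cite{GZ} equates the height of a Heegner point
with a central derivative. The absolute value of the idele class group
enters on both sides: heights are measured with it, and the $L$-function
is differentiated in its direction. Perrin-Riou \cite{PR} proved the
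formula with a $p$-adic logarithm in its place. Mazur and Tate
\cite{MT1}, \cite{MT2} proposed to use the projection to a finite ray
class group, in which case one has to differentiate a group ring element
made of modular symbols.

Bruinier and Yang \cite{BY} conjectured a version of the Gross-Zagier
formula for orthogonal Shimura varieties of any dimension. They proved its
Archimedean part, and the whole formula in some cases of dimension at most
$2$. Andreatta, Goren, Howard and Madapusi Pera \cite{AGHM1} proved it for
maximal lattices and odd fundamental discriminants. In this paper we show
that their formula is one component of an identity between idele classes,
and we prove that identity.

\medskip

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, $n\geq1$,
and let $L\subset V$ be a maximal even lattice with dual $L'$. We write
$\calX$ for the integral model of the associated $\GSpin$ Shimura variety,
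and $\hat\omega$ for its metrized tautological bundle. Let
$f\in H_{1-n/2,\bar\rho_L}$ be a harmonic weak Maass form, in the notation
of \cite{BY}. We call $f$ \emph{integral} if the coefficients $c^+(m,\mu)$
of its holomorphic part are integers for $m<0$ and real for $m=0$. The
Heegner divisor $\calZ(f)=\sum_{m>0,\mu}c^+(-m,\mu)\calZ(m,\mu)$ and the
regularized theta lift $\Phi(\cdot,f)$ then define a hermitian line bundle
$\hat\calZ(f)$ on $\calX$. The form $f$ also determines a cusp form
$\xi(f)\in S_{1+n/2,\rho_L}$.

Let $U\subset V$ be a negative definite plane, and put $V_+=U^\perp$,
$P=L\cap V_+$ and $N=L\cap U$. We assume throughout that the even Clifford
algebra of $N$ is the maximal order of a field $k=\Q(\sqrt D)$ of odd
discriminant $D<-3$. Apart from the exclusion of $D=-3$, these are the
hypotheses of \cite{AGHM1}. Let $h$ be the class number and $\chi$ the
quadratic character of $k$.

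Let $\beta\in V_+$, and let $M$ be its order in $V_+/P$. We assume
throughout that \emph{every prime dividing $M$ splits in $k$}. The Eichler
transformation attached to $\beta$ moves the CM cycle of $U$ to a CM cycle
$\calZ(U,\beta)$ of conductor $M$. It is the spectrum of $\OO_F$, where
$F$ is the ring class field of conductor $M$. The ray class field of $k$
modulo $M$ is an unramified extension of $F$ with Galois group
\[
G_M=(\Z/M\Z)^\times/\{\pm1\}.
\]
We write this group additively, and $[j]$ denotes the class of the ideal
$j\OO_k$. Hence the restriction of a hermitian line bundle $\hat\calM$ to
$\calZ(U,\beta)$ has two invariants: its arithmetic degree, and the Artin
symbol of its divisor class. We denote them by
\[
\langle\hat\calM,\calZ(U,\beta)\rangle_{Fal}\in\R,\qquad
\langle\calM,\calZ(U,\beta)\rangle_{M}\in G_M .
\]
Together they describe the norm to $k$ of the restricted bundle, as an
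idele class of level $M$.

For $g=\sum b(m,\mu)q^m\phi_\mu\in S_{1+n/2,\rho_L}$ we consider the
additively twisted Rankin $L$-function
\begin{equation}\label{eq:L}
\calL(g,\beta,s)=\Gamma\big(\tfrac{s+n}2\big)
\sum_{0\neq x\in V_+\cap L'}
\frac{S((x,\beta),s)\,\overline{b(Q(x),x)}}{(4\pi Q(x))^{(s+n)/2}},
\end{equation}
where
\[
S(y,s)=\frac{\sqrt{|D|}}{\pi}\sum_{r\geq1}\frac{\chi(r)\cos(2\pi ry)}{r^{s+1}}.
\]
For $\beta=0$ it is $S(0,s)$ times the function $L(g,U,s)$ of \cite{BY},
and $S(0,0)=h$. Its central values play the role of modular symbols.

\begin{theorem}\label{thm:int}
The function $\calL(g,\beta,s)$ continues holomorphically to $\Re(s)>-1$,
and $\sum_{j\in(\Z/M\Z)^\times}\calL(g,j\beta,0)=0$. If $f$ is integral,
then $\calL(\xi(f),\beta,0)\in\Z$.
\end{theorem}

The integers $\calL(\xi(f),j\beta,0)$, $j\in G_M$, are therefore the
coefficients of an element of the augmentation ideal $I\subset\Z[G_M]$.
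Its value at a primitive character $\psi$ is, up to a Gauss sum and a
Dirichlet $L$-value, the central value of the convolution of $\xi(f)$ with
$\sum_x\bar\psi((x,M\beta))q^{Q(x)}\phi_x$. Its derivative is its class in
$I/I^2\cong G_M$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every integral $f\in H_{1-n/2,\bar\rho_L}$ we have
\begin{align}
\langle\calZ(f),\calZ(U,\beta)\rangle_M
&=-\sum_{j\in G_M}\calL(\xi(f),j\beta,0)\,[j],\label{eq:finite}\\
\langle\hat\calZ(f)-c^+(0,0)\hat\omega,\,\calZ(U,\beta)\rangle_{Fal}
&=-\sum_{j\in(\Z/M\Z)^\times}\calL'(\xi(f),j\beta,0).\label{eq:real}
\end{align}
\end{theorem}

For $\beta=0$ this is \cite[Conjecture 1.1]{BY}, in the form and with the
sign of \cite[Theorem A]{AGHM1}. The new phenomenon is \eqref{eq:finite}.
It holds in $G_M$ itself, with no multiplier and no prime inverted. The
modulus may be even, need not be square-free, and may have factors in
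common with $|L'/L|$. The divisor may contain the cycle. In
Section~\ref{sect:ex} we give an example on a Hilbert modular surface in
which both sides have order $5$.

The condition on $M$ comes from the definition of the left hand side. At a
non-split prime $\ell\mid M$, the image of $\Z_\ell^\times$ in $G_M$
consists of inertia, so it carries no invariant of a line bundle on the
cycle. The hypotheses on $L$ and $N$ are needed for the intersection
numbers which we quote from \cite{AGHM1}, and we do not remove them.

If $M$ runs through the powers of a prime, we obtain a $p$-adic formula.
The definitions and the interpolation property are given in
Section~\ref{sect:padic}.

\begin{theorem}\label{thm:padic}
Let $n\geq2$, and let $p\nmid 2|L'/L|$ be split in $k$. Assume that $f$
has algebraic principal part and that $\xi(f)$ is an ordinary Hecke
eigenform at $p$. Let $\Omega$ be a compact open $\Z_p^\times$-stable set
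of primitive vectors of $P\otimes\Z_p$. Then the $p$-adic height
$\langle\calZ(f),\calZ(U,\Omega)\rangle_p$ and the $p$-adic $L$-function
$L_p(\xi(f),\Omega,s)$ exist, the latter vanishes at $s=0$, and
\[
\langle\calZ(f),\calZ(U,\Omega)\rangle_p=-\tfrac12L_p'(\xi(f),\Omega,0).
\]
\end{theorem}

The formula of \cite{BY} has been carried over to unitary groups and to big
CM cycles, see \cite{BHY}, \cite{AGHM2}; for recent work on heights of
small CM cycles see \cite{Gu}. These papers treat real valued heights. For
$n=1$, formula \eqref{eq:finite} has the shape of the leading term
conjecture of \cite{MT2}, which is studied by means of Kato's Euler system
in \cite{BKS} and \cite{BH}. The $p$-adic formula of Disegni and Liu
\cite{DL} concerns homologically trivial cycles of middle codimension. For
$n\geq2$ we know of no earlier formula, tame or $p$-adic, for the pairing
of Heegner divisors with CM cycles.

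The proof rests on a holomorphic kernel for $\calL(g,\beta,0)$ with
integral Fourier coefficients. They turn out to count vectors in the very
lattice which defines $\calZ(U,\beta)$. Away from $M$ we compare them with
the intersection numbers of \cite{AGHM1}. That the same divisor sums
govern every logarithm is an idea of \cite{PR}, and the use of norms from
ramified extensions to define heights goes back to \cite{MT1}. Unlike in
\cite{PR}, the primes dividing $M$ contribute. We compute their
contribution in Serre-Tate coordinates and match it with the degenerate
terms of the kernel by the Gross-Koblitz formula \cite{GK}. It takes over
the role which the Chowla-Selberg formula has in \cite{AGHM1}.

In Section~\ref{sect:an} we construct the kernel. In
Section~\ref{sect:cm} we define the cycles and their heights, and in
Section~\ref{sect:pull} we restrict Heegner divisors to them and prove
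Theorem~\ref{thm:main}. Section~\ref{sect:ex} contains the example and
Section~\ref{sect:padic} the proof of Theorem~\ref{thm:padic}.

\section{Twisted theta series and Eisenstein series}\label{sect:an}

We write $\tau=u+iv$, $e(z)=e^{2\pi iz}$ and $q=e(\tau)$. The letter
$\ell$ denotes a prime dividing $M$, and $\varphi$ is Euler's function.
Sums over $j$ run through $(\Z/M\Z)^\times$ unless stated otherwise. Put
$\Z_M=\prod_\ell\Z_\ell$ and $\Q_M=\prod_\ell\Q_\ell$. A subscript $M$ on a
lattice means the tensor product with $\Z_M$. Since $N_M$ is a hyperbolic
plane, we have
\[
L_M=P_M\oplus\Z_Me_+\oplus\Z_Me_-,\qquad Q(ce_++re_-)=cr.
\]
The Eichler transformation $g_\beta=1+\beta e_-\in\GSpin(V)(\Q_M)$
satisfies, for $x\in V_+$,
\begin{equation}\label{eq:eichler}
g_\beta^{-1}(x+ce_++re_-)=(x-c\beta)+ce_++\big(r+(x,\beta)-cQ(\beta)\big)e_-.
\end{equation}

\subsection{The Eisenstein series}
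Let $E_N(\tau,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}
[v^{s/2}\phi_0]|_{1,\rho_N}\gamma$, where $\Gamma=\mathrm{SL}_2(\Z)$. It
vanishes at $s=0$, and the constant term of the $\phi_0$-component of
$E_N'(\tau,0)$ is $\log v+\kappa$ for a constant $\kappa$, see
\cite[\S2.2]{BY}. The usual computation of its Fourier expansion (see
\cite[\S3]{BK}) gives
\begin{equation}\label{eq:eis}
S(0,s)E_N(\tau,s)=S(0,s)v^{s/2}\phi_0
-\sum_{\nu\in N'/N}\ \sum_{t\in Q(\nu)+\Z}J(t,s,v)
\sum_{c\geq1}\frac{a_\nu(c,t)}{c^{s}}\,q^t\phi_\nu .
\end{equation}
Here $c$ is the product of the index $r$ in $S(0,s)$ with the lower left
entry of $\gamma$, and
\begin{align*}
J(t,s,v)&=\frac i\pi\int_\R v^{s/2}\tau^{-1}|\tau|^{-s}e(-t\tau)\,du,\\
\sum_{c}\frac{a_\nu(c,t)}{c^{s}}&=\frac{L(\chi,s+1)}{\zeta(s)}
\sum_{c}\frac{\#\{x\in(\nu+N)/cN;\ Q(x)\equiv t\ (c)\}}{c^{s+1}}.
\end{align*}
The function $J$ is holomorphic for $\Re(s)>-1$, and
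$J(t,0,v)=1+\operatorname{sgn}(t)$. The second series is an Euler product.
Its factor at $p\nmid D$ is $\sum_{0\leq i\leq\ord_pt}\chi(p)^ip^{-is}$.
Its factor at $p\mid D$ is $1$ if $\nu_p\neq0$ or $t=0$, and
$1\pm p^{-(\ord_pt+1)s}$ otherwise. So the $a_\nu(c,t)$ are integers. As
$N'/N$ is anisotropic, $t=0$ forces $\nu=0$, and $a_0(c,0)=\chi(c)$.

If $(c,M)=1$, the definition of $a_\nu(c,t)$ makes sense for
$t\in Q(\nu)+\Z[1/M]$ and depends only on $t$ modulo $c\Z[1/M]$. Put
\[
A_\nu(t,s)=\sum_{(c,M)=1}a_\nu(c,t)c^{-s}.
\]
This is unchanged under $(t,\nu)\mapsto(M^2t,M\nu)$. For non-zero
$t\in Q(\nu)+\Z$, the omitted Euler factors have the value
$\prod_\ell(\ord_\ell t+1)\neq0$ at $s=0$. Since $E_N(\tau,0)=0$, it
follows that
\begin{equation}\label{eq:incoh}
A_\nu(t,0)=0\qquad\text{for all positive }t\in Q(\nu)+\Z[1/M].
\end{equation}

\subsection{The kernel function}
Let $\theta_P^\beta=\sum_{x\in P'}\cos(2\pi(x,\beta))q^{Q(x)}\phi_x$. For
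large $\Re(s)$ we define
\[
\calK(\tau,s;\beta)=\frac{\sqrt{|D|}}\pi\sum_{r\geq1}\frac{\chi(r)}{r^{s+1}}
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}
\big[\theta_P^{r\beta}\otimes v^{s/2}\phi_0\big]\big|_{1+n/2,\rho_{P\oplus N}}\gamma .
\]
We regard it as a form with representation $\rho_L$ by the trace map of
\cite[Lemma 3.1]{BY}. Unfolding gives
\begin{equation}\label{eq:unfold}
\calL(g,\beta,s)=\big(\calK(\cdot,s;\beta),g\big)_{Pet}.
\end{equation}

Fix $\mu\in L'/L$ and $m\in Q(\mu)+\Z$. Let $X_\mu\subset V_+$ be the
projection of $\mu+L[1/M]$. For $x\in X_\mu$ there is a unique
$\nu\in N'/N$ with $x+\nu\subset\mu+L[1/M]$. From now on $\nu$ denotes
this coset, and $t=m-Q(x)$. Put $\Lambda=g_\beta(\mu+L_M)$. For
$c\in\Q_M^\times$ let
\[
w(x,c)=\begin{cases}1,&\text{if }x+ce_++(t/c)e_-\in\Lambda,\\0,&\text{otherwise.}\end{cases}
\]
By \eqref{eq:eichler}, $w(x,c)=1$ means that
\begin{equation}\label{eq:w}
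c\in\Z_M,\qquad x-c\beta\in\mu+L_M,\qquad m-Q(x-c\beta)\in c\Z_M.
\end{equation}
In particular $w(x,c)$ depends only on the class of $c$ modulo the group
$1+M\Z_M$.

\begin{proposition}\label{prop:four}
The coefficient of $q^m\phi_\mu$ in $\calK(\tau,s;j\beta)$ is
$\sum_{x\in X_\mu}k_j(x,s)$, where
\[
k_j(x,s)=\epsilon(x)v^{s/2}S(j(x,\beta),s)
-\frac12J(t,s,v)\sum_\pm\sum_{c\geq1}a_\nu(c^*,t)\,w(x,\pm jc)\,c^{-s}.
\]
Here $c^*$ is the prime-to-$M$ part of $c$. Moreover, $\epsilon(x)=1$ if
$t=0$ and $x\in\mu+L$, and $\epsilon(x)=0$ otherwise.
\end{proposition}

\begin{proof}
By \eqref{eq:w}, replacing $\beta$ by $j\beta$ replaces $w(x,c)$ by
$w(x,jc)$, so we may take $j=1$. The trivial coset gives the first term.
Let $\gamma$ have lower row $(c_0,d)$ with $c_0>0$, and put $c=rc_0$. The
transformation law of Jacobi theta series (see \cite[Theorem 4.1]{Bo})
gives
\[
\theta_P^{r\beta}|\gamma=\frac12\sum_\pm\sum_{x_0\in P'}q^{Q(x_0)}
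e\big(\lambda_\pm(\tau+d/c_0)\big)\phi_{x_0},\qquad
\lambda_\pm=Q(x_0\pm c\beta)-Q(x_0).
\]
The term of $E_N$ belonging to $\gamma$ is a constant vector times the
function $v^{s/2}\tau^{-1}|\tau|^{-s}$, evaluated at $\tau+d/c_0$. So the
Poisson summation over $d$ which proves \eqref{eq:eis} applies, with this
function multiplied by $e(\lambda_\pm\tau)$. The triple $(x_0,c,\pm)$
therefore contributes
\[
-\tfrac12J(t_0-\lambda_\pm,s,v)\,a_\nu(c,t_0)\,c^{-s},\qquad t_0=m-Q(x_0),
\]
provided that $x_0+\nu\subset\mu+L$. Put $x=x_0\pm c\beta$. Then
$t=t_0-\lambda_\pm$ and $\lambda_\pm\in c\Z[1/M]$. As $\chi(\ell)=1$, the
number $a_\nu(c,t_0)$ is $a_\nu(c^*,t)$ if $t_0\in c\Z_M$, and zero
otherwise. Now use \eqref{eq:w}.
\end{proof}

Only vectors $x\in M^{-1}P'$ contribute. For $t\neq0$ the sum over $c$ is
finite, because $c$ divides a fixed multiple of $t$. In this case we put
\[
W(x,s)=\sum_{c\mid M^\infty}\sum_jw(x,jc)c^{-s},\qquad
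W(x)=W(x,0)=\sum_{c\in\Q_M^\times/(1+M\Z_M)}w(x,c),
\]
and we obtain
\begin{equation}\label{eq:sum1}
\sum_jk_j(x,s)=-J(t,s,v)A_\nu(t,s)W(x,s).
\end{equation}

Now let $t=0$. Let $c_\beta$ be the least positive integer with
$c_\beta\beta\in P$ and $c_\beta Q(\beta)\in\Z$. By \eqref{eq:eichler},
the vectors $e_-$ and $c_\beta e_+$ are primitive in $g_\beta L_M$. Hence
each of the sets
\[
C_\pm(x)=\{c\in\Q_M;\ x+ce_\pm\in\Lambda\}
\]
is empty, or a coset of $c_\beta\Z_M$ (for the sign $+$) or of $\Z_M$ (for
the sign $-$). Let $d_\pm$ be the order of this coset, and put
$d_\pm=\infty$ if the set is empty. A finite $d_\pm$ divides $M$, since
$C_\pm(x)$ is stable under multiplication by $1+M\Z_M$. We have $d_+=1$ if
and only if $d_-=1$, if and only if $x\in\Lambda$. Moreover, $d_-$ is
finite exactly when $\epsilon(x)=1$, and then it is the order of
$(x,\beta)$ in $\Q/\Z$. With $\varphi_s(d)=d^s\prod_{p\mid d}(1-p^{-s})$,
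M\"obius inversion gives
\begin{equation}\label{eq:sum2}
\frac1{\varphi(M)}\sum_jk_j(x,s)=
v^{s/2}S(0,s)\frac{\varphi_{-s}(d_-)}{\varphi(d_-)}
-J(0,s,v)L(\chi,s)\,c_\beta^{-s}\,\frac{\varphi_s(d_+)}{\varphi(d_+)}.
\end{equation}
Here and below, a term with $d_\pm=\infty$ is to be omitted.

Write $S(y)=S(y,0)$. For $y\in\Z[1/M]$ with $0\leq y<1$, the Fourier series
of the fractional part $\{\cdot\}$ and the value of the Hurwitz zeta
function at $0$ show that
\begin{equation}\label{eq:S}
S(y)=-\sum_{b\ (D)}\chi(b)\Big\{y+\frac b{|D|}\Big\}
=h-\sum_{0<b<|D|y}\chi(b)
=\sum_{0<c\in|D|y+\Z}\frac{\chi(c)}{c^{s}}\Big|_{s=0}.
\end{equation}
In the last sum $\chi$ is evaluated on $\Z[1/M]$ by reduction modulo $D$.
Consequently there are $y_\pm\in\Q/\Z$ of order $d_\pm$ such that
\begin{equation}\label{eq:k0}
k_j(x,0)=S(jy_-)-S(j^{-1}y_+)\in\Z.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:int}]
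Each $k_j(x,s)$ is holomorphic for $\Re(s)>-1$. Indeed, the Dirichlet
series which occur for $t=0$ have periodic coefficients of mean zero. Up to
a factor of polynomial growth, $k_j(x,s)q^m$ is bounded by
$e^{-2\pi v(Q(x)+|t|)}$. So $\calK$ continues to this half plane with
moderate growth, and \eqref{eq:unfold} continues $\calL$.

At $s=0$ only the terms with $t\geq0$ survive, and they are integers. For
$m\leq0$ this leaves only $x=0$, which gives $h-h=0$. Thus
$\calK(\tau,0;\beta)$ is a cusp form with integral coefficients. By
\eqref{eq:incoh}, \eqref{eq:sum1} and \eqref{eq:sum2} we have
$\sum_j\calK(\tau,0;j\beta)=0$. Finally, \cite[Proposition 3.5]{BF}
expresses the Petersson product with $\xi(f)$ by the principal part of $f$:
\begin{equation}\label{eq:pair}
\calL(\xi(f),j\beta,0)=\sum_{m>0,\,\mu}c^+(-m,\mu)\sum_{x\in X_\mu}k_j(x,0).
\end{equation}
This is an integer.
\end{proof}

\subsection{Derivatives}
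For each $\ell$ write $\ell\OO_k=\lambda\bar\lambda$. Choose a generator of
$\bar\lambda^h$, and let $u_\ell$ be its image in
$\OO_{k,\lambda}^\times=\Z_\ell^\times$. Up to sign it does not depend on
the choices. Let $[u_\ell]\in G_M$ be the class of the element of
$\Z_M^\times$ with component $u_\ell$ at $\ell$ and $1$ elsewhere. The
next lemma is of the type of the refined class number formula of Gross
\cite{Gr}.

\begin{lemma}\label{lem:gk}
Let $y\in\Q/\Z$ have order $d\mid M$. Then $\sum_jS(jy)[j]$ is equal to
$-2\frac{\varphi(M)}{\varphi(d)}[u_\ell]$ if $d>1$ is a power of $\ell$,
and to $0$ otherwise.
\end{lemma}

\begin{proof}
Put $\Pi_M(y)=\prod_jj^{S(jy)}\in(\Z/M\Z)^\times$. For $a\mid M$, the
definition of $S$ gives the distribution relation $\sum_{az=y}S(z)=S(y)$.
So $\sum_jS(jy)=0$ if $y\neq0$, and $\Pi_M(y)$ depends only on $d$.

First let $M=\ell^r$. By \eqref{eq:S} and Wilson's theorem,
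\[
\Pi_M(1/M)=\pm\prod_{0<b<|D|}\Big(\prod_{\substack{0<j<bM/|D|\\ \ell\nmid j}}j\Big)^{\chi(b)}
=\pm\prod_{0<b<|D|}\Gamma_\ell\big(\lceil bM/|D|\rceil\big)^{\chi(b)},
\]
where $\Gamma_\ell$ is Morita's gamma function. We have
$\lceil bM/|D|\rceil=(bM+b')/|D|$ with $0<b'<|D|$ and $\chi(b')=-\chi(b)$.
This integer is congruent to $b'/|D|$ modulo $M$. The Gross-Koblitz
formula gives
\[
\prod_{0<b<|D|}\Gamma_\ell(b/|D|)^{\chi(b)}=\pm u_\ell^2,
\]
see \cite[\S4]{GK}, and \cite{Ro} for the Gauss sum formula at $\ell=2$.
(The product over the $b$ with $\chi(b)=1$ is, up to sign and a power of
$\ell$, a product of Gauss sums. It lies in $k$, and generates
$\bar\lambda^h$ by Stickelberger's theorem. The reflection formula deals
with the other $b$.) Hence $\Pi_M(1/M)=\pm u_\ell^{-2}$. For $d>1$ the
distribution relation gives $\Pi_M(y)=\Pi_M(1/M)^{M/d}$, and clearly
$\Pi_M(0)=\pm1$.

In general write $M=\ell^rM'$ with $\ell\nmid M'$. Let $y_\ell$ be the
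$\ell$-primary part of $y$, and $d'$ the prime-to-$\ell$ part of $d$. We
sum first over $j$ modulo $M'$. By the distribution relation, $\Pi_M(y)$
is congruent modulo $\ell^r$ to
\[
\prod_{a\mid d'}\Pi_{\ell^r}(ay_\ell)^{\boldsymbol\mu(d'/a)\varphi(M')/\varphi(d')},
\]
where $\boldsymbol\mu$ is the M\"obius function. This is $1$ if $d'>1$,
and $\Pi_{\ell^r}(y)^{\varphi(M')}$ if $d'=1$. The signs disappear unless
$M'\leq2$, and then they disappear in $G_M$.
\end{proof}

We treat both derivatives at once by putting
\[
\partial k(x)=\Big(\sum_jk_j'(x,0),\ \sum_{j\in G_M}k_j(x,0)[j]\Big)\in\R\times G_M .
\]
For a positive rational number $c$ prime to $M$ let
$\langle c\rangle=(2\log c,[c])$. Let
\[
\delta(d)=\frac{\varphi(M)}{\varphi(d)}\big(h\log\ell,\,[u_\ell]\big)
\]
if $d>1$ is a power of $\ell$ dividing $M$, and $\delta(d)=0$ otherwise.

\begin{proposition}\label{prop:der}
Let $x\in X_\mu$.
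\begin{enumerate}
\item[(i)] If $t>0$, then $\partial k(x)=W(x)\sum_{(c,M)=1}a_\nu(c,t)\langle c\rangle$.
\item[(ii)] If $t=0$ and $x\notin\Lambda$, then $2\partial k(x)=-2\delta(d_-)-2\delta(d_+)$.
\item[(iii)] If $t=0$ and $x\in\Lambda$, then
$\partial k(x)=\big(h\varphi(M)(\log v+\kappa+\log c_\beta),0\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first components are obtained by differentiating \eqref{eq:sum1} and
\eqref{eq:sum2}. In (iii) one compares with the constant term of
\eqref{eq:eis}. For the second components we may assume $M>2$. Then (ii)
and (iii) follow from \eqref{eq:k0} and Lemma~\ref{lem:gk}. In (i) the
second component is
\[
-\sum_{(c,M)=1}a_\nu(c,t)\sum_{c_1\mid M^\infty}\sum_jw(x,jcc_1)[j]
=-\sum_{(c,M)=1}a_\nu(c,t)\sum_{c_1\mid M^\infty}\sum_jw(x,jc_1)\big([j]-[c]\big).
\]
The terms with $[j]$ cancel by \eqref{eq:incoh}.
\end{proof}

\section{Refined heights of CM cycles}\label{sect:cm}

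\subsection{The integral model}
We recall what we need from \cite[\S2]{AGHM1} and \cite[\S4]{AGHM2}. The
stack $\calX$ carries the Kuga-Satake abelian scheme $A$. For a connected
scheme $B\to\calX$ there is a positive definite space $V(A_B)_\Q$ of
special quasi-endomorphisms, with subsets $V_\mu(A_B)$. The divisor
$\calZ(m,\mu)$ classifies the elements of $V_\mu(A_B)$ of norm $m$. Near a
geometric point it is, \'etale locally, a sum of Cartier divisors, one for
each such element.

The set $V_\mu(A_B)$ is cut out by one condition for every prime $p$. If
$p$ is invertible on $B$, the $p$-adic realization has to lie in the coset
$\mu$. If $L_p$ is unimodular, the quasi-endomorphism has to be
$p$-integral. In general one embeds $L$ into a lattice $L^\diamond$ of
signature $(n^\diamond,2)$ which is unimodular at $p$, and chooses a vector
$\mu^\perp\perp L$ with $\mu+\mu^\perp\subset L_p^\diamond$. Then $\omega$
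is pulled back from the larger Shimura variety, and the condition on $x$ is
that $x+\mu^\perp$ be $p$-integral there. We metrize $\omega$ by
$\|z\|^2=-(z,\bar z)/(4\pi e^{\gamma})$, with Euler's constant $\gamma$.

\subsection{The cycles}
Let $T=\GSpin(U)$, so that $T(\Q)=k^\times$. Its action on $U$ is by
$a\mapsto a/\bar a$. Let $z_U^\pm$ be the plane $U(\R)$ with its two
orientations. We define $Z(U,\beta)$ as the Shimura variety of $T$ of level
$\{a\in\hat\OO_k^\times;\ a\equiv\bar a\ (M)\}$, mapped to $\calX_\Q$ by
$(z_U^\pm,a)\mapsto(z_U^\pm,ag_\beta)$. This is well defined, since
conjugation by such a unit changes $\beta$ only modulo $P_M$. The coarse
space is $\operatorname{Spec}F$, and $[F:k]=h\varphi(M)$.

CM points have potentially good reduction, so they extend to integral
points of $\calX$. The stabilizers are $\{\pm1\}$, and they act trivially
on $\omega$ and on special endomorphisms. Therefore $\omega$ and the
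bundles $\OO(\calZ(m,\mu))$ descend to
\[
\calY=\calZ(U,\beta):=\operatorname{Spec}\OO_F.
\]
We write $\calY_0=\calZ(U,0)=\operatorname{Spec}\OO_H$, where $H$ is the
Hilbert class field.

The following facts about $\calY_0$ are proved in \cite[\S\S4--5]{AGHM1},
see also \cite[\S6]{BY}. Degrees are taken on the stack in \cite{AGHM1}, so
they are half of ours.
\begin{enumerate}
\item[(a)] Over $\calY_0$ we have $V(A_B)_\Q=V_+\oplus V(E_B)_\Q$, where
$V(E_B)_\Q$ is the space of special quasi-endomorphisms attached to $N$ and
the CM elliptic curve $E$. It vanishes at points of characteristic zero and
at ordinary points. The set $V_\mu(A_B)$ consists of the sums $x+x'$ with
$x\in P'$, $x'\in V_\nu(E_B)$ and $x+\nu\subset\mu+L$.
\item[(b)] For $t>0$ let $n_p(t,\nu)$ be the number of pairs $(y,x')$ with
$y\in\calY_0(\bar{\mathbb F}_p)$, $x'\in V_\nu(E_y)$ and $Q(x')=t$. Each
pair is counted with the length of the locus in $\calY_0$ to which $x'$
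deforms. Then $\sum_pn_p(t,\nu)\log p$ is $-h$ times the $(t,\nu)$-th
coefficient of $E_N'(\tau,0)$. By \eqref{eq:eis} this is
$-2\sum_ca_\nu(c,t)\log c$.
\item[(c)] We have $\langle\hat\omega,\calY_0\rangle_{Fal}=h\kappa$. This
is the Chowla-Selberg formula.
\end{enumerate}

\subsection{The heights}
Since $\OO_k^\times=\{\pm1\}$, the group $G_M$ embeds into the ray class
group of $k$ modulo $M$, and the quotient is $\operatorname{Gal}(F/k)$. It
meets the image of each $\OO_{k,\lambda}^\times$ trivially, as one sees
from the component at $\bar\lambda$. So the ray class field is unramified
over $F$. If $\ell^r\,\|\,M$, the ramification index of $\lambda$ in $F$ is
$\varphi(\ell^r)$.

For a hermitian line bundle on $\calY$, let $\hgt\in\R\times G_M$ be the
pair consisting of its arithmetic degree and the Artin symbol of the
divisor of a rational section. A divisor on $\calY$ is given the Green
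function $0$.

\begin{lemma}\label{lem:ht}
\begin{enumerate}
\item[(i)] If $\mathfrak z$ is a divisor prime to $M$ with
$\norm_{F/k}\mathfrak z=c\OO_k$ and $c\in\Q_{>0}$, then
$\hgt(\mathfrak z)=\langle c\rangle$.
\item[(ii)] If $d>1$ is a power of $\ell$ dividing $M$, then the divisors
$(\lambda\OO_F)^{1/\varphi(d)}$ and $(\bar\lambda\OO_F)^{1/\varphi(d)}$
have height $\delta(d)$.
\item[(iii)] A line bundle pulled back from $\calY_0$ has trivial Artin
symbol.
\end{enumerate}
\end{lemma}

\begin{proof}
The Artin symbol is the ray class of the norm to $k$, which gives (i). For
(ii), put $i=\varphi(M)/\varphi(d)$, and let $\varpi$ be the generator of
$\lambda^h$ with image $u_\ell$ at $\bar\lambda$. Represent the first
divisor by an idele supported above $\lambda$. Its norm is supported at
$\lambda$ and has valuation $hi$. Dividing by $\varpi^i$, we get a unit
idele with components $\varpi^{-i}$ outside $\lambda$. Its class lies in
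$G_M$, so it is congruent modulo $M$ to $a^{-1}$ for an integer $a$, and
the class is $[a]$. The component at $\bar\lambda$ gives
$a\equiv u_\ell^i\pmod{\ell^r}$. Moreover $a\equiv1\pmod{M/\ell^r}$,
because $\varphi(M/\ell^r)$ divides $i$. The second divisor is treated in
the same way.

For (iii), let $\mathfrak a$ be an ideal of $H$ prime to $M$. Its norm to
$k$ is principal, and the $\varphi(M)$-th power of a generator is congruent
to $1$ modulo $M$.
\end{proof}

\section{Pull-back of Heegner divisors}\label{sect:pull}

\subsection{The places not dividing $M$}
Let $p\nmid M$ be a prime, and let $x\in X_\mu$ with $t>0$. Hecke
translation by $g_\beta$ gives a quasi-isogeny between the abelian schemes
over $\calY$ and over $\calY_0$. It identifies the spaces $V(A_B)_\Q$, and
the conditions defining $V_\mu(A_B)$ at all primes not dividing $M$. Let
$n_p(x)$ be the number of pairs $(y,x')$ with
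$y\in\calY(\bar{\mathbb F}_p)$, $x'\in V(E_y)_\Q$, $Q(x')=t$ and
$x+x'\in V_\mu(A_y)$, counted with lengths as in (b).

For $t<0$ we define $n_\infty(t,\nu)$ and $n_\infty(x)$ in the same way.
Now $y$ runs through complex points, $x'$ through $U$, the integrality
conditions refer to the lattice at $y$, and each pair is counted once.

\begin{lemma}\label{lem:count}
Let $p\nmid M$ or $p=\infty$. There are numbers $n_p^M(t,\nu)$, unchanged
under $(t,\nu)\mapsto(M^2t,M\nu)$, such that $n_p(x)=W(x)n_p^M(t,\nu)$, and
such that
\[
n_p(t,\nu)=n_p^M(t,\nu)\prod_\ell(\ord_\ell t+1)\qquad\text{for }t\in Q(\nu)+\Z.
\]
\end{lemma}

\begin{proof}
At a geometric point $y_0$ of $\calY_0[1/M]$, the $M$-adic realization of
$N$ is $\OO_k$-linearly isometric to $N_M$. So an element $x'$ of norm $t$
has a realization $ce_++(t/c)e_-$, with $c$ well defined up to
$\Z_M^\times$. Fix a class in $\Q_M^\times/\Z_M^\times$. Let $n_p^M(t,\nu)$
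count, with lengths, the pairs $(y_0,x')$ for which $c$ lies in this class
and $x'$ satisfies the conditions for the coset $\nu$ at all primes not
dividing $M$.

The group $T(\Q_M)$ acts on $\calY_0[1/M]$ by automorphisms, which are
covered by quasi-isogenies of degree supported at $M$. They preserve the
conditions away from $M$ and the lengths. They permute the classes of $c$
transitively, because $T(\Q_M)\to\mathrm{SO}(U)(\Q_M)=\Q_M^\times$ is onto.
So $n_p^M$ does not depend on the class. The map $x'\mapsto Mx'$ now gives
the invariance. There are $\prod_\ell(\ord_\ell t+1)$ classes for which $c$
and $t/c$ are integral, which proves the displayed formula.

Finally, $\calY\to\calY_0$ is \'etale over $\Z[1/M]$. The points above
$y_0$ correspond to the isometries with $N_M$ modulo $1+M\Z_M$. So the
condition at $M$ on $x+x'$ holds at exactly $\sum_jw(x,jc)$ of them.
Summing over the classes of $c$ gives the factor $W(x)$.
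\end{proof}

By (b), \eqref{eq:incoh} and the lemma, we have
$\sum_pn_p^M(t,\nu)\log p=-2\sum_{(c,M)=1}a_\nu(c,t)\log c$. This holds
first for positive $t\in Q(\nu)+\Z$, and then in general by scaling. Let
$\mathfrak z(x)$ be the divisor on $\calY$ formed by the pairs counted by
the $n_p(x)$. It is supported above non-split primes, so its norm to $k$ is
determined by its norm to $\Q$. Hence Lemma~\ref{lem:ht}(i) and
Proposition~\ref{prop:der}(i) give
\begin{equation}\label{eq:z1}
\hgt(\mathfrak z(x))=-W(x)\sum_{(c,M)=1}a_\nu(c,t)\langle c\rangle=-\partial k(x)
\qquad(t>0).
\end{equation}

\subsection{The primes dividing $M$}
The points of $\calY$ of characteristic $\ell$ are ordinary, so their space
of special quasi-endomorphisms is $V_+$. Only the $x\in X_\mu$ with $t=0$
matter here. For such an $x$, let $\mathfrak z(x)\subset\calY$ be the locus
where $x\in V_\mu(A)$.

\begin{lemma}\label{lem:st}
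Label the two primes above each $\ell$ suitably as $\lambda_\pm$.
\begin{enumerate}
\item[(i)] Let $t=0$. If $x\in\Lambda$, then $\mathfrak z(x)=\calY$.
Otherwise $\mathfrak z(x)$ is the sum of the divisors
$(\lambda_\pm\OO_F)^{1/\varphi(d_\pm)}$ over those signs for which $d_\pm$
is a power of a prime $\ell$.
\item[(ii)] We have
$\hgt(\hat\omega)=\big(h\varphi(M)(\kappa+\log c_\beta),0\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\ell$ is invertible, the condition on $x$ at $\ell$ is
$x\in\Lambda_\ell$. So it suffices to study the condition at $\ell$ over
the valuation ring $R$ of a completed algebraic closure of $F$ at a prime
above $\ell$. Replacing $(L,x)$ by $(L^\diamond,x+\mu^\perp)$ does not
change the $\ell$-components of $C_\pm(x)$ or of $c_\beta$. We may thus
assume that $L_\ell$ is unimodular.

The Tate module of $A$ is the lattice $g_\beta C(L_\ell)$ in the Clifford
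algebra $C(V_\ell)$. The field $k$ acts on the left, and $k\otimes\Q_\ell$
has the idempotents $e_+e_-$ and $e_-e_+$. So the multiplicative part of
$A[\ell^\infty]$ corresponds to $e_-C(V_\ell)$ above one prime $\lambda_-$
of $k$, and to $e_+C(V_\ell)$ above the other prime $\lambda_+$. Fix one
of the signs, and let $b$ generate $g_\beta L_\ell\cap\Q_\ell e_\pm$. Let
$b^*\in\Q_\ell e_\mp$ satisfy $(b,b^*)=1$.

We use the Iwasawa decomposition for the stabilizer of $\Q_\ell b$. It
gives a vector $\eta\in V_+\otimes\Q_\ell$, a unimodular lattice
$L_1=P_1\oplus\Z_\ell b\oplus\Z_\ell b^*$ with
$P_1\subset V_+\otimes\Q_\ell$, and a free $C(L_1)$-module $H_1$ of rank
one, such that
\[
g_\beta L_\ell=(1+\eta b)L_1(1+\eta b)^{-1},\qquad
g_\beta C(L_\ell)=(1+\eta b)H_1.
\]
By \eqref{eq:eichler}, the $\ell$-component of $C_\pm(x)$ is non-empty
exactly when $x\in P_1$. Its order $d$ is then the order of $(x,\eta)$ in
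$\Q_\ell/\Z_\ell$.

We have $H_1=H^0\oplus H^{et}$ with $H^0=bH_1$ and $H^{et}=b^*H_1$. This is
the Tate module of a split ordinary $\ell$-divisible group. The group
$A[\ell^\infty]$ is the extension of the same \'etale part by the same
multiplicative part whose Serre-Tate parameter is, up to sign, the torsion
point
\[
\eta b\in\Hom(H^{et},H^0\otimes\Q_\ell/\Z_\ell).
\]
Now $x$ is integral on the special fiber if and only if it preserves $H^0$
and $H^{et}$, that is, if and only if $x\in P_1$. In this case it is
integral over an Artinian base exactly when it commutes there with the
parameter \cite[Theorem 2.1]{Ka}. In the Clifford algebra we have
\[
x\eta b-\eta bx=(x,\eta)b,
\]
and $b:H^{et}\to H^0$ is an isomorphism. So the locus is defined by
$\zeta-1$, where $\zeta$ is a root of unity of order $d$. This is $0$ if
$d=1$, and has valuation $\ord(\ell)/\varphi(d)$ otherwise. Taking into
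account the conditions at the other primes dividing $M$, we obtain (i).

The fiber of $\omega$ is a saturated line in
$\Hom(\operatorname{Lie}A,(\operatorname{Lie}A^\vee)^\vee)$. After
trivializing $\Z_\ell(1)$, this module is $\Hom(H^0,H^{et})\otimes R$,
compatibly with quasi-isogenies. The elements of the line are odd, commute
with the right action of $C(V)$, and anticommute with $V_+$. So they are
the multiples of $b^*$, and $b^*$ is a generator. We have $b^*=e_+$ above
$\lambda_-$, and $b^*=c_\beta^{-1}e_-$ above $\lambda_+$. Therefore
$\hat\omega|_\calY$ is the pull-back of $\hat\omega|_{\calY_0}$, multiplied
by the fractional ideal $\prod_\ell\lambda_+^{-\ord_\ell c_\beta}$, with
unchanged metric. Now (ii) follows from (c) and Lemma~\ref{lem:ht}(iii).
\end{proof}

Together with Lemma~\ref{lem:ht}(ii) and Proposition~\ref{prop:der}(ii),
this gives
\begin{equation}\label{eq:z2}
2\hgt(\mathfrak z(x))=2\delta(d_-)+2\delta(d_+)=-2\partial k(x)
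\qquad(t=0,\ x\notin\Lambda).
\end{equation}

\subsection{Improper intersections}
Let $m>0$, $t=0$ and $x\in\Lambda$. Then the branch $\calZ_x$ of
$\calZ(m,\mu)$ contains $\calY$. As in \cite{BHY} and \cite{AGHM1}, we use
an adjunction isomorphism. Let $\mathcal I$ be the ideal of $\calZ_x$. We
may again assume that $L$ is unimodular at the prime in question. The
crystalline realization of $x$ extends over the first infinitesimal
neighborhood of $\calZ_x$, and pairing with it gives a map
$\omega|_{\calZ_x}\to\mathcal I/\mathcal I^2$. By Grothendieck-Messing
theory its image cuts out the locus to which $x$ lifts (see
\cite[\S4.3]{AGHM2}). So it is onto, and hence an isomorphism of line
bundles. Over $\C$ it is $z\mapsto(x,z)$, so these maps glue to an
isomorphism $\OO(\calZ_x)|_\calY\cong\omega^{-1}|_\calY$.

The squared norm of the section $(x,\cdot)$ of $\omega^{-1}$ at $z$ is
$e^\gamma a$, where $a=4\pi|Q(x_z)|$ and $x_z$ is the projection of $x$ to
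the negative plane of $z$. The singular term of the theta integral
belonging to $x$ is $\int_1^\infty e^{-av}\,dv/v=-\log(e^\gamma a)+o(1)$,
and its regularized value at $a=0$ is $0$. So after dividing by these
sections, the Green function at $y\in\calY(\C)$ is the value $\Phi(y,f)$
of the regularized integral. Put
\[
\varrho=\sum_{m\geq0,\,\mu}c^+(-m,\mu)\,\#\{x\in X_\mu\cap\Lambda;\ t=0\},
\qquad\Phi(\calY,f)=\sum_{y\in\calY(\C)}\Phi(y,f).
\]
We have shown that
\begin{multline}\label{eq:dec}
\hgt(\hat\calZ(f))-c^+(0,0)\hgt(\hat\omega)\\
=\sum_{m>0,\,\mu}c^+(-m,\mu)\sideset{}{'}\sum_x\hgt(\mathfrak z(x))
-\varrho\hgt(\hat\omega)+\big(\tfrac12\Phi(\calY,f),0\big).
\end{multline}
Here $\sum'$ runs through the $x\in X_\mu$ with $t>0$, or with $t=0$ and
$x\notin\Lambda$. Real multiples of $\hgt(\hat\omega)$ make sense, as its
second component vanishes.

\subsection{Proof of Theorem \ref{thm:main}}
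Let
\[
(B_\infty,B_M)=\sum_{m\geq0,\,\mu}c^+(-m,\mu)\sum_{x\in X_\mu,\ t\geq0}\partial k(x),
\]
with the terms $\log v$ omitted. The involution $(x,\mu)\mapsto(-x,-\mu)$
preserves $c^+(-m,\mu)$, $\mathfrak z(x)$ and $\partial k(x)$. It has no
fixed point with $x\neq0$, so the factor $2$ in \eqref{eq:z2} loses
nothing. By \eqref{eq:z1}, \eqref{eq:z2}, Lemma~\ref{lem:st}(ii) and
Proposition~\ref{prop:der}(iii), the right hand side of \eqref{eq:dec} is
\[
\big(\tfrac12\Phi(\calY,f)-B_\infty,\ -B_M\big).
\]
By \eqref{eq:pair} we have $B_M=\sum_{j\in G_M}\calL(\xi(f),j\beta,0)[j]$.
This proves \eqref{eq:finite}.

For \eqref{eq:real} we follow \cite[\S4.1]{BY}. Let
$\mathbf L=-2iv^2\partial/\partial\bar\tau$, and put
$\calK'=\sum_j\calK'(\tau,0;j\beta)$. We claim that
\begin{equation}\label{eq:lower}
\mathbf L\calK'=\frac12\sum_{y\in\calY(\C)}\theta_L(\tau,y),
\end{equation}
where $\theta_L$ is the Siegel theta function. By the Siegel-Weil formula
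\cite[\S2.2]{BY} we have
$h\mathbf LE_N'(\tau,0)=\frac12\sum_{y\in\calY_0(\C)}\theta_N(\tau,y)$. For
$t<0$, this identity, \eqref{eq:eis} and Lemma~\ref{lem:count} give
\[
-v^2\frac{\partial}{\partial v}\frac{\partial J}{\partial s}(t,0,v)\,A_\nu(t,0)
=\tfrac12ve^{4\pi tv}n_\infty^M(t,\nu).
\]
Multiplying by $W(x)$ and using \eqref{eq:sum1}, we see that the terms with
$t<0$ agree in \eqref{eq:lower}. The terms with $t\geq0$ agree by
Proposition~\ref{prop:der}, since $\calY$ has $2h\varphi(M)$ complex
points. This proves the claim.

We insert \eqref{eq:lower} into the regularized integral and apply Stokes'
theorem on the fundamental domain truncated at height $v$. This gives
\[
\tfrac12\Phi(\calY,f)=\lim_{v\to\infty}
\Big(\int_0^1\langle f,\calK'\rangle\,du-\varrho h\varphi(M)\log v\Big)
-(\calK',\xi(f))_{Pet}.
\]
The non-holomorphic part of $f$ and the terms with $t<0$ contribute nothing
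to the limit, which is therefore $B_\infty$. By \eqref{eq:unfold}, the
Petersson product is $\sum_j\calL'(\xi(f),j\beta,0)$. This proves
\eqref{eq:real}.\qed

\section{An example with $n=2$}\label{sect:ex}

Take the Hilbert modular surface of discriminant $29$, and the plane $U$ of
\cite[\S8.1]{BY} with $D=-7$. The lattice $P$ has a basis $b_1,b_2$ in
which $Q=7X^2+7XY+9Y^2$. Let $\beta=b_2/11$, so that $M=11$ and
$u_{11}=\pm4$. Let $\mu$ be the class of $x_1=(2b_2-b_1)/29$, and let $f$
be $q^{-1/29}(\phi_\mu+\phi_{-\mu})+O(1)$.

For $m=1/29$ only two vectors contribute at $s=0$. The first is $x_1$, with
$t=0$ and $d_\pm=11$. The second is $x_2=x_1-\beta$, with $t=2/121$,
$W(x_2)=1$ and $A_0(t,s)=(1+2^{-s})(1-7^{-s})$.
Proposition~\ref{prop:four} gives the following values.
\[
\begin{array}{c|rrrrr}
j&1&2&3&4&5\\\hline
k_j(x_1,0)&2&0&0&-2&0\\
k_j(x_2,0)&-1&0&1&1&-1\\
\calL(\xi(f),j\beta,0)&2&0&2&-2&-2
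\end{array}
\]
So the right hand side of \eqref{eq:finite} is $2([4]+[5]-[3])=2[3]$. On
the left hand side, the intersections in characteristic $7$ contribute
$2[49]$, and those in characteristic $11$ contribute $4[u_{11}]$. The sum
is again $2[3]$, a generator of $G_{11}\cong\Z/5\Z$.

\section{$p$-adic heights and $p$-adic $L$-functions}\label{sect:padic}

We keep the hypotheses of Theorem~\ref{thm:padic} and fix an embedding
$\bar\Q\to\bar\Q_p$. After scaling, we may assume that the principal part
of $f$ is $p$-integral. Put $g=\xi(f)$ and $X=V_+\cap L'$. For
$0\neq x\in X$ write $B(x)=\overline{b(Q(x),x)}$. The form $g$ is an
eigenform of the Hecke operator of index $p^2$, so the formulas of
\cite[\S4]{BS} give algebraic numbers $\alpha,\alpha'$ with
\begin{equation}\label{eq:hecke}
B(p^2x)-(\alpha+\alpha')B(px)+\alpha\alpha'B(x)=0,\qquad\alpha\alpha'=p^n,
\end{equation}
for all such $x$. That $g$ is \emph{ordinary} means that $\alpha$ can be
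taken to be a $p$-adic unit. The function
$B_\alpha(x)=(B(px)-\alpha'B(x))/(\alpha-\alpha')$ satisfies
$B_\alpha(px)=\alpha B_\alpha(x)$, and we use this to extend it to the
non-zero vectors of $X[1/p]$.

Let $\eta$ be a locally constant $\bar\Q$-valued function on
$P_p\setminus pP_p$, extended by zero. Let $\hat\eta$ be its Fourier
transform, where $P_p$ has volume $1$. For large $r$ put
\[
\mathfrak m_r(\eta,s)=\sum_{z\in P/p^rP}\eta(z)\calL(g,z/p^r,s).
\]

\begin{proposition}\label{prop:measure}
The $p$-adic limit
$\mathfrak m(\eta)=\lim_{r\to\infty}\alpha^{-r}\mathfrak m_r(\eta,0)$
exists and defines a bounded measure. It vanishes on odd functions and on
$\Z_p^\times$-invariant functions. If $\eta(jz)=\psi(j)\eta(z)$ for an even
character $\psi\neq1$ of $\Z_p^\times$, then
\[
\mathfrak m(\eta)=(1-p^{n-1}/\alpha)^{-1}\calL_\alpha(\eta,0),
\]
where $\calL_\alpha(\eta,s)$ is the holomorphic continuation of
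\[
\frac{\sqrt{|D|}}\pi\Gamma\big(\tfrac{s+n}2\big)L(\bar\psi\chi,s+1)
\sum_{0\neq y\in X[1/p]}\frac{\hat\eta(y)B_\alpha(y)}{(4\pi Q(y))^{(s+n)/2}}.
\]
\end{proposition}

\begin{proof}
We decompose $\eta$ under $\Z_p^\times$. If $\eta$ is odd or invariant,
then $\mathfrak m_r(\eta,0)=0$, because $\calL$ is even in $\beta$ and by
Theorem~\ref{thm:int}. In the remaining case $\hat\eta$ has compact support
not containing $0$, and $\hat\eta(jy)=\bar\psi(j)\hat\eta(y)$. For an
integer $a$ we have
\[
\sum_{z\in P/p^rP}\eta(z)\cos\big(2\pi a(x,z)/p^r\big)=p^{rn}\hat\eta(ax/p^r).
\]
We insert this into \eqref{eq:L} and put $i=\ord_pa$ and $y=p^{i-r}x$. We
find that $p^{rs}\mathfrak m_r(\eta,s)$ is given by the series for
$\calL_\alpha(\eta,s)$, with $B_\alpha(y)$ replaced by
\[
I_r(y)=\sum_{i\geq0,\ p^{r-i}y\in X}p^{i(n-1)}B(p^{r-i}y).
\]
If $r$ is large, then $p^ry\in X$ for all $y\in X[1/p]$ in the support of
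$\hat\eta$, and $I_{r+1}(y)-p^{n-1}I_r(y)=B(p^{r+1}y)$. Hence
\[
I_{r+2}-(\alpha'+p^{n-1})I_{r+1}+\alpha'p^{n-1}I_r=(\alpha-\alpha')\alpha^{r+1}B_\alpha .
\]
This continues $\calL_\alpha(\eta,s)$ to $\Re(s)>-1$, and shows that its
value at $0$ is algebraic. It also shows that the sequence
\[
\mathfrak m_r(\eta,0)-\alpha^r(1-p^{n-1}/\alpha)^{-1}\calL_\alpha(\eta,0)
\]
satisfies the linear recursion with roots $\alpha'$ and $p^{n-1}$. Both
have positive valuation, as $n\geq2$. So the sequence tends to $0$.
Finally, all values $\calL(g,\beta,0)$ are $p$-integral by
\eqref{eq:pair}. So the functionals $\alpha^{-r}\mathfrak m_r(\cdot,0)$
have norm at most $1$, and so does their limit.
\end{proof}

Fix a basis of $P$. For a primitive $z\in P_p$, let $\vartheta(z)$ be the
first coordinate of $z$ which is a unit. We define
\[
L_p(g,\Omega,s)=\int_\Omega\exp\big(s\log_p\vartheta(z)\big)\,d\mathfrak m(z).
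\]
Since $\mathfrak m$ kills invariant functions, this vanishes at $s=0$. For
the same reason, its derivative at $0$ does not change if $\vartheta$ is
replaced by another continuous $\Z_p^\times$-valued function which is
homogeneous of degree one.

For large $r$, let $\calZ_r(U,\Omega)$ be the sum of the cycles
$\calZ(U,z/p^r)$, where $z\in P$ runs through representatives for the
$\Z_p^\times$-orbits in $\Omega$ modulo $p^r$. The logarithm maps $G_{p^r}$
to $\Z_p/p^r\Z_p$. Extending linearly in the divisor, we define
\[
\langle\calZ(f),\calZ(U,\Omega)\rangle_p
=\lim_{r\to\infty}\alpha^{-r}\log_p\langle\calZ(f),\calZ_r(U,\Omega)\rangle_{p^r},
\]
where the $r$-th term is defined modulo $p^r$.

\begin{proof}[Proof of Theorem \ref{thm:padic}]
We choose the representatives with $\vartheta(z)\equiv1\pmod{p^r}$. Both
sides of \eqref{eq:finite} are linear in the principal part of $f$, so we
obtain
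\[
\log_p\langle\calZ(f),\calZ_r(U,\Omega)\rangle_{p^r}\equiv
-\frac12\sum_{z\in\Omega\bmod p^r}\calL(g,z/p^r,0)\log_p\vartheta(z)\pmod{p^r}.
\]
For any $i$, the function $\log_p\vartheta$ on $\Omega$ is congruent modulo
$p^i$ to a locally constant $\Z$-valued function $\eta$. For large $r$ the
right hand side is then congruent to $-\frac12\mathfrak m_r(\eta,0)$ modulo
$p^i$. By Proposition~\ref{prop:measure}, the limit defining the height
exists and equals
$-\frac12\int_\Omega\log_p\vartheta\,d\mathfrak m=-\frac12L_p'(g,\Omega,0)$.
\end{proof}

\begin{thebibliography}{AGHM2}

\bibitem[AGHM1]{AGHM1} \emph{F. Andreatta, E. Goren, B. Howard, and K. Madapusi Pera},
Height pairings on orthogonal Shimura varieties, Compos. Math. \textbf{153} (2017), 474--534.

\bibitem[AGHM2]{AGHM2} \emph{F. Andreatta, E. Goren, B. Howard, and K. Madapusi Pera},
Faltings heights of abelian varieties with complex multiplication, Ann. of Math. \textbf{187} (2018), 391--531.

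\bibitem[Bo]{Bo} \emph{R. Borcherds}, Automorphic forms with singularities on Grassmannians,
Invent. Math. \textbf{132} (1998), 491--562.

\bibitem[BF]{BF} \emph{J. H. Bruinier and J. Funke}, On two geometric theta lifts,
Duke Math. J. \textbf{125} (2004), 45--90.

\bibitem[BHY]{BHY} \emph{J. H. Bruinier, B. Howard, and T. Yang},
Heights of Kudla-Rapoport divisors and derivatives of $L$-functions, Invent. Math. \textbf{201} (2015), 1--95.

\bibitem[BK]{BK} \emph{J. H. Bruinier and U. K\"uhn},
Integrals of automorphic Green's functions associated to Heegner divisors,
Int. Math. Res. Not. \textbf{2003:31} (2003), 1687--1729.

\bibitem[BS]{BS} \emph{J. H. Bruinier and O. Stein},
The Weil representation and Hecke operators for vector valued modular forms, Math. Z. \textbf{264} (2010), 249--270.

\bibitem[BY]{BY} \emph{J. H. Bruinier and T. Yang},
Faltings heights of CM cycles and derivatives of $L$-functions, Invent. Math. \textbf{177} (2009), 631--681;
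arXiv:0807.0502.

\bibitem[BH]{BH} \emph{D. Bullach and M. Honnor},
On the refined `Birch--Swinnerton-Dyer type' conjectures of Mazur and Tate, arXiv:2511.07203.

\bibitem[BKS]{BKS} \emph{D. Burns, M. Kurihara, and T. Sano},
On derivatives of Kato's Euler system and the Mazur-Tate conjecture, arXiv:2103.11535.

\bibitem[DL]{DL} \emph{D. Disegni and Y. Liu}, A $p$-adic arithmetic inner product formula, arXiv:2204.09239.

\bibitem[Gr]{Gr} \emph{B. Gross}, On the values of abelian $L$-functions at $s=0$,
J. Fac. Sci. Univ. Tokyo \textbf{35} (1988), 177--197.

\bibitem[GK]{GK} \emph{B. Gross and N. Koblitz}, Gauss sums and the $p$-adic $\Gamma$-function,
Ann. of Math. \textbf{109} (1979), 569--581.

\bibitem[GZ]{GZ} \emph{B. Gross and D. Zagier}, Heegner points and derivatives of $L$-series,
Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[Gu]{Gu} \emph{Z. Guo}, Heights of small CM cycles on unitary Shimura varieties, arXiv:2610.25538.

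\bibitem[Ka]{Ka} \emph{N. Katz}, Serre-Tate local moduli. In: Surfaces alg\'ebriques,
Lecture Notes in Math. \textbf{868}, Springer (1981), 138--202.

\bibitem[MT1]{MT1} \emph{B. Mazur and J. Tate}, Canonical height pairings via biextensions.
In: Arithmetic and Geometry I, Progr. Math. \textbf{35}, Birkh\"auser (1983), 195--237.

\bibitem[MT2]{MT2} \emph{B. Mazur and J. Tate}, Refined conjectures of the ``Birch and Swinnerton-Dyer type'',
Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem[PR]{PR} \emph{B. Perrin-Riou}, Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques,
Invent. Math. \textbf{89} (1987), 455--510.

\bibitem[Ro]{Ro} \emph{A. Robert}, The Gross-Koblitz formula revisited,
Rend. Sem. Mat. Univ. Padova \textbf{105} (2001), 157--170.

\end{thebibliography}
\end{document}
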